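\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\op}{\mathrm{op}}

\title[Cauchy transforms beyond freeness]{Operator-valued Cauchy transforms beyond freeness: o-minimality for hyperbolic groups and weakly interacting random matrices}
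\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Linearization and subordination describe a polynomial in free variables by finitely many equations. We show that such a finite description does not require freeness. Over any word-hyperbolic group, the inverse of a matrix with exponentially decaying entries is a globally subanalytic function of the coefficients, on the whole set where it exists. No selfadjointness, positivity or genericity is assumed. It follows that every Brown measure consists of finitely many analytic pieces, that resolvents grow at most polynomially, that the Fuglede--Kadison determinant is continuous, and that the singularities of spectral distributions are bounded in number and type uniformly in the coefficients. The results also hold for all polynomials in weakly coupled multi-matrix limits and in $q$-Gaussians with small $q$.
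\end{abstract}

\maketitle

\section{Introduction}

The distribution of a polynomial in free variables can be computed. Belinschi, Mai and Speicher \cite{BMS} linearize the polynomial and obtain the operator-valued Cauchy transform of the resulting pencil from a fixed point equation for finitely many matrices. The method extends to the Brown measure of polynomials that are not selfadjoint \cite{BSS}. For semicircular or Haar unitary variables the equations are algebraic, and much of the qualitative theory rests on this \cite{Ao,Sa,SS,An}.

There are two standard ways to lose freeness. One can impose relations on the variables, or one can let the underlying random matrices interact. In both cases the subordination equation disappears, and the following questions arise.

\begin{problem}
Is the operator-valued Cauchy transform of such variables still governed, up to the boundary of its domain, by finitely many analytic equations in finitely many unknowns?
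\end{problem}

\begin{problem}
What do the spectrum and the Brown measure of an arbitrary polynomial in such variables look like, and how do they depend on its coefficients?
\end{problem}

We answer both questions in the following setting. Let $\Gamma$ be a word-hyperbolic group with neutral element $o$ and word length $|\cdot|$. Let $\cS$ be the convolution algebra of all $a\colon\Gamma\to\C$ with $\sum_x e^{2\delta|x|}|a(x)|^2<\infty$ for some $\delta>0$. A matrix $A\in M_n(\cS)$ acts boundedly on $\ell^2(\Gamma)^n$, and we put $\tau(A)=\operatorname{Tr}A(o)$. The algebra $\cS$ contains $\C\Gamma$. For free $\Gamma$ it also contains semicircular families and the limits of weakly interacting random matrices (Section 5).

A subset of $\R^N$ is \emph{definable} if it is globally subanalytic, that is, if it belongs to the o-minimal structure $\R_{\rm an}$. These are the sets obtained from semialgebraic sets and graphs of analytic functions on compact cubes by finitely many products, Boolean operations and projections. A function is definable if its graph is. We use their standard properties from \cite{DM}.

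\begin{theorem}\label{main}
Let $\V\subset M_n(\cS)$ be a finite-dimensional subspace. The set $\Omega$ of those $A\in\V$ that are invertible on $\ell^2(\Gamma)^n$ is definable. For every $B\in M_n(\cS)$ the function $A\mapsto\tau(A^{-1}B)$ is definable on $\Omega$.
\end{theorem}

In particular, the operator-valued Cauchy transform $(b,A)\mapsto(b-A)^{-1}(o)$, with $b\in M_n(\C)$, is definable on its entire domain. Its analyticity inside the domain is obvious. The content of the theorem lies at the boundary, which may be approached in any way and where the inverse may blow up.

Recall that the Brown measure of $A$ is $\frac1{2\pi n}$ times the Laplacian of $z\mapsto\tau(\log|z-A|)$. For selfadjoint $A$ it is the distribution of $A$.

\begin{theorem}\label{conseq}
Let $\V$ be as above.
\begin{enumerate}
\item There are an integer $N$ and a finite set $\mathcal E\subset\mathbb Q$ with the following property. The distribution of every selfadjoint $A\in\V$ consists of at most $N$ atoms and a density that is real analytic off at most $N$ points. On each side of each point, the density vanishes or has a convergent Puiseux expansion with leading exponent in $\mathcal E$.
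\item The spectrum of every $A\in\V$ is subanalytic, and near it $\|(z-A)^{-1}\|\le C\operatorname{dist}(z,\operatorname{sp}A)^{-k}$ for some $C$ and $k$. The Brown measure of $A$ consists of finitely many atoms, real analytic densities on finitely many analytic arcs, and a real analytic density on the rest of the plane.
\item The Fuglede--Kadison determinant $\exp\tau(\log|A|)$ is continuous on $\V$ and vanishes only at the non-injective $A$. Elsewhere its logarithm is locally H\"older continuous. The Brown measure is weakly continuous on $\V$.
\end{enumerate}
\end{theorem}

For groups that are not virtually free, the literature contains little of this kind, even for one selfadjoint operator. Keller, Lenz and Warzel \cite{KLW} point out how little is known about hyperbolic tessellations, and Bordenave \cite{Bo} proves logarithmic regularity under indicability assumptions. Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{Go} find the leading singularity of the Green function of a symmetric random walk at the spectral radius. They use Ancona's inequalities, which depend on positivity.

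The closest earlier work is the proof of the strong Atiyah conjecture for torsion-free hyperbolic groups by Bunina, Miasnikov and Muliarchyk \cite{BMM}. They choose an operator variationally and obtain rapid decay of an associated projection by counting geodesic cuts. Lemmas \ref{lewis} and \ref{smooth} below are a version of these two steps, and we claim no novelty for them.

Our replacement for subordination is the identity $[f,R]=R[A,f]R$, where $R=A^{-1}$ and $f$ cuts a geodesic in the middle. It is a geometric form of the identity $\partial R=R\otimes R$ behind Voiculescu's approach to subordination \cite{Vo}. A reduction of Kuranishi type turns it into a finite system as long as $R$ stays bounded in a weak norm. The main difficulty is that $R$ need not stay bounded. We restore boundedness by a linearization adapted to the boundary point, followed by a rescaling. The models for this are Cohn's factorization theory \cite{Co}, Langton's semistable reduction, Luna's slice theorem and the norm minimization of Kempf and Ness.

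Our bounds are not effective. We do not treat strongly coupled matrix models, or the convergence of eigenvalues to the Brown measure.

Section 2 derives the finite system. Section 3 develops the factorization theory on which the linearization is based. Section 4 combines the two and proves both theorems. Section 5 gives examples.

\section{The cut equation and its reduction to finitely many unknowns}

We use the metric $d(x,y)=|xy^{-1}|$, the spheres $S_k$ about $o$, and the Gromov products $(x|y)_p$, omitting $p$ when $p=o$. Fix an integer $h\ge1$ with $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-h$ for all points.

For a function $u$ on $\Gamma$ with values in a Hilbert space, $u_k$ is its restriction to $S_k$, and
$$\|u\|_{s,p}^2=\sum_x e^{2s\,d(x,p)}|u(x)|^2,\qquad \lambda^\delta_k(u)^2=\sum_j e^{-\delta|j-k|}\|u_j\|_0^2 .$$
Here $\|\cdot\|_s=\|\cdot\|_{s,o}$, and $\ell^2_s$ is the corresponding space. The Hilbert spaces $H^{\pm2}$ and $\A_s$ are defined in the same way, with the weight $e^{s|x|}$ replaced by $(1+|x|)^{\pm2}$ and $(1+|x|)^2e^{s|x|}$.

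An \emph{HS matrix of rate} $\delta>0$ is a function $A\in\ell^2_\delta$ whose values are Hilbert--Schmidt operators between separable Hilbert spaces. The word \emph{matrix} alone means a finite matrix over $\cS$. Such an $A$ acts by $(Au)(x)=\sum_yA(xy^{-1})u(y)$ and commutes with right translations.

Hyperbolic groups satisfy the Haagerup inequality \cite[Proposition 4.3]{OR}:
\begin{equation}\label{haag}
\|(A_mu_l)_k\|_0\le C\|A_m\|_0\|u_l\|_0 .
\end{equation}
The operator-valued case follows from the scalar one by taking pointwise norms. We use two standard consequences.
\begin{itemize}
\item We have $\|A\|_\op\le C\|A\|_{H^2}$, so convolution is continuous on $H^2$ and on $\A_s$ for $s>0$. By duality, $H^{-2}$ is an $H^2$-bimodule, and $\|Y\|_{H^{-2}}\le C\tau(Y)$ for positive $Y\in M_m(L\Gamma)$.
\item If $A$ has rate $\delta$, then $e^{s|\cdot|}Ae^{-s|\cdot|}$ is bounded on $\ell^2$ and norm continuous in $s$ for $|s|<\delta$. Hence $M_n(\cS)$ is closed under holomorphic functional calculus. Likewise, if $A$ is an HS matrix and $1+A$ is invertible, then $(1+A)^{-1}-1$ is an HS matrix.
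\end{itemize}

Fix $\epsilon>0$ and a metric $\varrho$ on $\Gamma$ such that $\varrho(x,y)\le e^{-\epsilon(x|y)}\le C\varrho(x,y)$ for $x\ne y$ \cite[Chapter 7]{GH}. Except in Lemma \ref{comm}, all rates are taken to be at most $\epsilon/8$.

\begin{definition}
A \emph{cut} is a function $f\colon\Gamma\to[0,1]$ with $|f(x)-f(y)|\le Le^{-\epsilon(x|y)_p}$. Only the constant $L$ depends on the base point $p$. The \emph{shadow} of $x$ is
$$\Sh(x,c)=\{y:(y|x)\ge|x|-c\}=\{y:(y|o)_x\le c\}.$$
A \emph{cut system at level} $k$ is a family $(f_x)_{x\in S_k}$ in which $f_x$ is a cut with constant $L$ at the base point $x$ and is supported in $\Sh(x,c)$. The constants $L$ and $c$ will never depend on $k$.
\end{definition}

The shadows $\Sh(x,c)$, $x\in S_k$, have overlap bounded independently of $k$. Write $U\Subset U'$ if $U$ has positive $\varrho$-distance from the complement of $U'$. Then further sets can be inserted between $U$ and $U'$, and some cut equals $1$ on $U$ and $0$ off $U'$. Note that $\Sh(x,c)\Subset\Sh(x,c+h)$.

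\begin{lemma}\label{comm}
Let $A$ have rate $\delta\le\epsilon/4$. For a cut $f$ and a cut system at level $k$,
\begin{align}
\|[A,f]v\|_\delta&\le C\|A\|_\delta\|v\|_{-\delta/2},\label{c1}\\
\sum_{x\in S_k}\|[A,f_x]v\|_{\delta,x}^2&\le C\|A\|_\delta^2\,\lambda_k^\delta(v)^2.\label{c2}
\end{align}
In \eqref{c1} both norms $\|\cdot\|_\delta$ may be replaced by that of $\A_\delta$. If $v$ is operator-valued, its values may be measured in operator norm on the right.
\end{lemma}

\begin{proof}
Let $|y|=i$, $|y'|=l$, $m=d(y,y')$ and $t=(y|y')$, so that $i=m+2t-l$. Then
$$e^{\delta i}|f(y)-f(y')|\le Le^{\delta m}e^{-(\epsilon-2\delta)t}e^{-\delta l}.$$
For fixed $t$ and $l$ apply \eqref{haag} and take the $\ell^2$ norm in $i$. Summing over $t$ and $l$ gives \eqref{c1}. For $\A_\delta$ use also $1+i\le(1+m)(1+2t)$.

For \eqref{c2} split $v$ into its parts on and off $\Sh(x,c)$. The first part is handled by \eqref{c1} at the base point $x$ and bounded overlap. The image of the second part is supported in the shadow, where $d(x,y)\le i-k+2c$. Since $(y|y')_x\ge(t-k)_+$ and $t\le l$, we have there
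$$e^{\delta d(x,y)}|f_x(y)-f_x(y')|\le Ce^{\delta m}e^{-\delta|t-k|}e^{-\delta|l-t|}.$$
This bound does not involve $x$. By bounded overlap and \eqref{haag}, the square root of the total contribution is at most $C\|A\|_\delta\sum_l(1+|l-k|)e^{-\delta|l-k|}\|v_l\|_0$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We need two kinds of cut systems.

\emph{Partitions.} For $x\in S_k$ put $\varphi_x=(2-e^{\epsilon k}\varrho(x,\cdot))_+$. Let $f_x=\varphi_x/\sum_{x'}\varphi_{x'}$ on $\{|y|\ge k\}$, where the denominator is at least $1$, and let $f_x=0$ elsewhere. Then $f_x$ is supported in a shadow of $x$, and $|f_x(y)-f_x(y')|\le Ce^{-\epsilon((y|y')-k)_+}$. For $y$ in that shadow, $(y|y')_x\le((y|y')-k)_++C$. So this is a cut system, and $\sum_xf_x$ is the indicator of $\{|y|\ge k\}$.

\emph{Midpoint cuts.} Let $c=3h+1$, $|g|\ge2c$ and $l=\lfloor|g|/2\rfloor$. On a geodesic from $o$ to $g$ take the points $p$ and $a$ of lengths $l$ and $l+c$. Choose a cut $f_g$ that equals $1$ where $(y|a)_p\ge c-h$ and $0$ where $(y|a)_p<c-2h$. We take it to be the translate by $p$ of one of finitely many fixed cuts. Then $f_g(g)=1$ and $f_g(o)=0$. By hyperbolicity, $(y|o)_p\le h$ on the support of $f_g$, and $(y|g)_p\le c$ on the support of $1-f_g$. For given $l$, the $f_g$ therefore fall into boundedly many cut systems at level $l$. The functions $f'_g(y)=1-f_g(yg)$, based at $pg^{-1}$, do the same at levels $l$ and $l+1$.

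If $A$ is an invertible matrix of rate $\delta$ and $R=A^{-1}$, then $[f_g,R]=R[A,f_g]R$. This gives the \emph{cut equation}
\begin{equation}\label{cut}
R(g)=\Q_A(R,R)(g)\quad(|g|\ge2c),\qquad\text{where }\ \Q_A(r,r')(g)=\big(r*[A,f_g]r'\big)(g).
\end{equation}
By \eqref{haag}, the norm of $r*u$ on the spheres of radii $l$ and $l+1$ about $p$ is at most $C\lambda_l^\delta(r)\|u\|_{\delta,p}$. Together with \eqref{c2}, this gives
\begin{equation}\label{Qest}
\|\Q_A(r,r')_j\|_0\le C\|A\|_\delta\,\lambda_l^\delta(r)\,\lambda_l^\delta(r'),\qquad l=\lfloor j/2\rfloor .
\end{equation}

\begin{theorem}\label{kur}
Let $y\mapsto A(y)\in M_n(\ell^2_\delta)$ be holomorphic near $y_*\in\C^N$. Let $s=\delta/4$, and suppose that $(y_*,r_*)$ is a limit in $\C^N\times M_n(\ell^2_{-s})$ of pairs $(y,A(y)^{-1})$. Then there are a bounded definable set $\X\subset\C^{N'}$ and a map $\xi\mapsto(y(\xi),r(\xi))$, holomorphic near $\overline\X$, such that:
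\begin{enumerate}
\item every pair $(y,A(y)^{-1})$ near $(y_*,r_*)$ is the image of some $\xi\in\X$;
\item for such a $\xi$, we have $r(\xi')=A(y(\xi'))^{-1}$ for all $\xi'\in\X$ near $\xi$.
\end{enumerate}
\end{theorem}

\begin{proof}
The sequence $e^{-sl}\lambda_l^\delta(r)$ has $\ell^2$ norm at most $C\|r\|_{-s}$. By \eqref{Qest}, $\Q_A$ is therefore a bounded bilinear map on $M_n(\ell^2_{-s})$, and $r_*$ solves \eqref{cut}. Moreover, $e^{-sl}\lambda_l^\delta(r_*)\to0$. So for large $L$ the map $r\mapsto1_{|g|\ge L}\Q_{A(y)}(r,r)$ is a $\frac12$-contraction near $(y_*,r_*)$.

By the implicit function theorem, the nearby solutions of \eqref{cut} on $\{|g|\ge L\}$ are parametrized holomorphically by $\xi=(y,1_{|g|<L}\,r)$. Let $\X$ be the subset of a small ball where also $A(y)*r(\xi)=1$. It is the restriction of an analytic subset of a larger ball, so it is definable. This gives (1).

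Suppose that (2) fails along a sequence $\xi'\to\xi$, and put $R=r(\xi)$. Normalize the differences $r(\xi')-A(y(\xi'))^{-1}$ in $\ell^2_{-s}$. By the contraction property, their restrictions to $\{|g|<L\}$ have norm at least $\frac12$. So they have a weak limit point $b\ne0$. It satisfies $Ab=0$ for $A=A(y(\xi))$, and $b=\Q_A(R,b)+\Q_A(b,R)$ on $\{|g|\ge L\}$.

Since $R\in M_n(\cS)$, we have $\lambda_l^\delta(R)=O(e^{-\mu l})$ for some $\mu>0$. If $\|b_j\|_0=O(e^{\sigma j})$ with $0\le\sigma\le s$, then \eqref{Qest} improves $\sigma$ to $(\sigma-\mu)/2$. After finitely many steps $b\in\ell^2$, which contradicts the invertibility of $A$.
\end{proof}

\section{Factorization of matrices over $\cS$}

Theorem \ref{kur} requires the inverses to converge in $\ell^2_{-s}$. To arrange this we will linearize along a factorization into irreducible matrices. The first task is to show that range projections decay exponentially, and it takes three lemmas. The first uses a determinant maximization in the manner of Lewis \cite{Le}.

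\begin{lemma}\label{lewis}
Let $P\in L\Gamma\bar\otimes B(\mathcal H)$ be a projection of finite trace, and put $\mathcal N=P\ell^2\cap\ell^2_\delta$. There is an HS matrix $B$ of rate $\delta$, with columns in $\mathcal N$, such that every $u\in\mathcal N$ equals $Bv$ for some $v$ with $\|v\|_0\le\|u\|_\delta$.
\end{lemma}

\begin{proof}
Point evaluations are Hilbert--Schmidt on $P\ell^2$, so the inclusion $\mathcal N\subset\ell^2_{\delta/2}$ is compact. To a positive operator $\Sigma=\sum_jb_j\otimes\bar b_j$ on $\mathcal N$ of trace at most $1$, associate the convolution operator $F_\Sigma=\sum_jb_jb_j^*$. We have $\|b'b^*\|_\op\le C\|b'\|_{\delta/2}\|b\|_{\delta/2}$. Hence $\Sigma\mapsto F_\Sigma$ is affine and continuous from the weak$^*$ topology to the norm topology.

For $t>0$ choose $\Sigma_t$ maximizing $\tau\log(1+F_\Sigma/t)$, and write $F=F_{\Sigma_t}$. Differentiate towards $u\otimes\bar u$, where $\|u\|_\delta=1$. This gives
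$$\langle(t+F)^{-1}u,u\rangle\le\tau\big(F(t+F)^{-1}\big)\le\tau(P).$$
Hence $|\langle u,w\rangle|^2\le\tau(P)\langle(t+F)w,w\rangle$ for all $w\in\ell^2$. Let $\sum_j b_j\otimes\bar b_j$ be a limit point of $\Sigma_t$ as $t\to0$, and let $B$ have the columns $\tau(P)^{1/2}b_j$. Then $|\langle u,w\rangle|\le\|B^*w\|_0$ for all $w$, which is equivalent to the claim.
\end{proof}

\begin{lemma}\label{smooth}
Let $B$ be an HS matrix of rate $\delta$, and let $Q$ be the projection onto $(\ker B)^\perp$. If $\tau(Q)<\infty$ and $\|Qv\|_0\le C\|Bv\|_\delta$ for all $v\in\ell^2$, then $Q\in H^2$.
\end{lemma}

\begin{proof}
Choose a bounded map $J\colon\ell^2_\delta\to\ell^2$ with $JBv=Qv$ whenever $v\in\ell^2$ and $Bv\in\ell^2_\delta$. Let $J_p$ be its translate to $p$. Regard $\psi=1-Q$ as an operator-valued function. Since $B\psi=0$, we have $Qf\psi=J_p[B,f]\psi$ for every cut $f$. The identity $[f,Q]=(Qf(1-Q))^*-Qf(1-Q)$ gives
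$$|Q(g)|\le|(Qf_g\psi)(g)|+|(Qf_g'\psi)(g^{-1})| .$$
Each term is evaluated at distance at least $l=\lfloor|g|/2\rfloor$ from the base point of its cut.

Write $B=B'+B''$, where $B'$ has finite support and finite rank and $\|B''\|_\delta$ is small. Apply \eqref{c2} to $B''$ at rate $\delta$ and to $B'$ at rate $2\delta$. The map $J$ is compact on the functions in $\ell^2_{2\delta}$ with values in a fixed finite-dimensional space. On these functions, the norm of $1_{|x|\ge l}J$ therefore tends to $0$. We obtain
$$\|Q_{2l}\|_0^2+\|Q_{2l+1}\|_0^2\le\theta_l\big(e^{-\delta l}+\lambda^\delta_l(Q)^2\big),\qquad\theta_l\to0 .$$
Multiply by $\min(1+l,n)^4$ and sum over $l$. The sums are finite because $\|Q\|_0^2=\tau(Q)$. The terms with large $l$ are absorbed by the left side, uniformly in $n$. Now let $n\to\infty$.
\end{proof}

The third lemma says that a solution of a homogeneous system cannot be cut into solutions. The repeated cuts in its proof resemble the barriers of \cite{GL}.

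\begin{lemma}\label{nocut}
Let $B^{(1)},B^{(2)}$ be HS matrices with $m<\infty$ columns, of rates $\delta_1,\delta_2$. Assume that for some $s>0$
\begin{equation}\label{apriori}
\|v\|_s\le C\big(\|B^{(1)}v\|_{\delta_1}+\|B^{(2)}v\|_{\delta_2}\big),\qquad v\in\cS^m .
\end{equation}
Call $\psi\in H^{-2}$ a solution if $B^{(1)}\psi=0$ and $B^{(2)}\psi=0$. If $\psi$ is a solution and $f\psi+\cS^m$ contains a solution for every cut $f$, then $\psi=0$.
\end{lemma}

\begin{proof}
We may assume $s\le\delta_i/2$. Fix $U'\subset\Gamma$. Consider the space of solutions $\chi$ with $1_{U'}\chi\in\cS^m$, normed by $\|\cdot\|_{-s}$. We claim that for $U\Subset U'$ the map $I_U\colon\chi\mapsto1_U\chi\in\ell^2_s$ is Hilbert--Schmidt.

Take $U\Subset U_1\Subset U_2\Subset U'$ and a cut $f$ that equals $1$ on $U$ and $0$ off $U_1$. Applying \eqref{apriori} to $f\chi$ and using \eqref{c1}, we get
$$\|I_U\chi\|_s\le C\|1_{U_2}\chi\|_{-s}+C\sum_i\|1_{U_1}B^{(i)}1_{U_2^c}\chi\|_{\delta_i}.$$
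The operators in the sum are Hilbert--Schmidt on $\ell^2_{-s}$. Indeed, $(x|y)$ is bounded for $x\in U_1$ and $y\notin U_2$. So only boundedly many such pairs have given $g=xy^{-1}$ and $l=|y|$, and they satisfy $|x|\le|g|-l+C$.

The inequality first shows that all the $I_U$ are bounded. The inclusion $\ell^2_s\subset\ell^2_{-s}$ belongs to a Schatten class of finite exponent $p$. So if all $I_U$ have Schatten exponent $q$, the inequality improves $1/q$ to $\min(1/2,1/q+1/p)$. Finitely many steps prove the claim.

Now take the partition at a large level $k$, and choose solutions $\psi^x=f_x\psi-v^x$ with $v^x\in\cS^m$. Then $B^{(i)}v^x=[B^{(i)},f_x]\psi$. By \eqref{apriori} at the base point $x$ and by \eqref{c2}, we have $\sum_x\|\psi^x\|_{-s,x}^2\le Ck^4$. The difference $\psi-\sum_x\psi^x$ is a solution in $\cS^m$, so it vanishes.

The function $y\mapsto f_x(yx)$ is supported in $\{(y|x^{-1})\le c\}$ for a fixed integer $c$. Let $a$ be the point of length $c+2h+1$ on a geodesic from $o$ to $x^{-1}$. That support is disjoint from $U'=\Sh(a,h)$, while $x^{-1}\in U=\Sh(a,0)$. There are only finitely many $a$. So the claim, applied to $y\mapsto\psi^x(yx)$, gives
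$$|\psi^x(o)|\le\kappa(x)\|\psi^x\|_{-s,x}$$
for a fixed $\kappa\in\ell^2_s$. Summing over $x\in S_k$ yields $|\psi(o)|\le Ck^2e^{-sk}$, so $\psi(o)=0$. The same holds for every translate of $\psi$.
\end{proof}

\begin{theorem}\label{proj}
If an HS matrix has finitely many columns, then its range projection is an HS matrix.
\end{theorem}

\begin{proof}
Let $P$ be the projection and $\delta$ the rate of the matrix. The space $\mathcal N$ of Lemma \ref{lewis} is dense in $P\ell^2$. Take the matrix provided by that lemma. By Lemma \ref{smooth}, its support projection $Q$ lies in $H^2$. Truncation and functional calculus give a projection $e\in M_m(\cS)$, of some rate $\delta'\le\delta$, with $\|e-Q\|_\op\le\frac12$.

Let $B$ consist of the first $m$ columns. Since $Q$ maps $e\ell^2$ onto $Q\ell^2$, we have $\mathcal N\subset Be\ell^2$. Also, for $\C^m$-valued $v\in\ell^2$ and every $p$,
\begin{equation}\label{local}
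\|v\|_0\le2\|Qv\|_0+2\|(1-e)v\|_0\le2\|Bv\|_{\delta,p}+2\|(1-e)v\|_{\delta',p}.
\end{equation}

Suppose $[v]=\|Bv\|_\delta+\|(1-e)v\|_{\delta'}$ is finite. Apply \eqref{local} to the pieces $f_xv$ of a partition, with $p=x$. By \eqref{c2},
$$\sum_{j\ge k}\|v_j\|_0^2\le Ce^{-2\delta'k}[v]^2+C\lambda_k^{\delta'}(v)^2 .$$
Multiply by $e^{2sk}$, where $s\le\delta'/4$, and sum over $k\le n$. The coefficient of $\|v_j\|_0^2$ on the left is $\sum_{k\le\min(j,n)}e^{2sk}$. On the right it is at most $C_1e^{2s\min(j,n)}$, with $C_1$ independent of $s$ and $n$. For small $s$ and large $\min(j,n)$, the first is at least twice the second. Hence $\|v\|_s\le C[v]$.

Thus the pair $(B,1-e)$ satisfies \eqref{apriori}, and $\mathcal N\subset Be\cS^m$. In particular $B\cS^m=Be\cS^m$. We deduce:
\begin{equation}\label{dagger}
\text{if $\psi$ is a solution and $Bf\psi\in P\ell^2$ for all cuts $f$, then $\psi=0$.}
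\end{equation}
Indeed, $Bf\psi=[B,f]\psi$ then lies in $\mathcal N$. So $Bef\psi=Bf\psi+B[e,f]\psi$ equals $Bv$ for some $v\in e\cS^m$. The solution $ef\psi-v$ lies in $f\psi+\cS^m$, and Lemma \ref{nocut} applies.

Let $T=eB^*Be$, an injective operator on $e\ell^2$. Suppose $Y_t=eY_te$ are positive with $\tau(Y_t)=1$ and $\tau(TY_t)\to0$. Then the $Y_t$ are bounded in $H^{-2}$, and $BY_t\to0$ pointwise. So some column of a limit point is a nonzero solution $\psi$.

If $\tau(T^{-1})=\infty$, we may take $Y_t=(T+t)^{-1}/\tau((T+t)^{-1})$ with $t\to0$. Then even $\|BY_t\|_0\to0$. Since $(1-P)[B,f]Y_t=-(1-P)fBY_t$, the solution $\psi$ contradicts \eqref{dagger}. So $\tau(T^{-1})<\infty$, which means $BeT^{-1}\in\ell^2$. From $P=(BeT^{-1})eB^*$ we get
$$\|Pw\|_0\le C\|eB^*w\|_\op\le C\|eB^*w\|_{H^2}.$$
Lemma \ref{smooth}, applied to $eB^*$, now gives $P\in H^2$.

Consequently the identity $PB=B$ can be applied to vectors in $H^{-2}$, and every solution satisfies the hypothesis of \eqref{dagger}. So there is no nonzero solution. Taking for $Y_t$ normalized spectral projections of $T$, we see that $T$ is bounded below. Hence $P=Be(T+1-e)^{-1}eB^*$ is an HS matrix.
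\end{proof}

\begin{corollary}\label{noeth}
Let $\M\subset\cS^n$ be a right submodule. Then $\M\cap\ell^2_\delta$ is closed in $\ell^2_\delta$ and lies in the module generated by finitely many of its elements.
\end{corollary}

\begin{proof}
Let $U$ be an HS matrix with $n$ rows, and let $Q$ be the range projection of $U^*$. Let $\Pi$ project onto the first $m$ coordinates. By Theorem \ref{proj}, $Z=1-Q(1-\Pi)Q$ is invertible for large $m$, and then $U=U\Pi QZ^{-1}$. So all square summable combinations of the columns of $U$ lie in the module generated by the first $m$ columns.

Every element of the closure of $\M\cap\ell^2_\delta$ has the form $\sum_j2^{-j}u^{(j)}$ with $u^{(j)}\in\M$ and $\sum_j\|u^{(j)}\|_\delta^2<\infty$. This proves closedness. For the second claim, take $U$ with columns spanning a dense subspace of $\M\cap\ell^2_\delta$, and apply closedness to the module generated by its first $m$ columns.
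\end{proof}

\begin{definition}
A \emph{bundle} is a module $E=e\cS^n$, where $e\in M_n(\cS)$ is a projection. A matrix $A\colon E\to F$ between bundles is \emph{full} if it is injective with dense range on the $\ell^2$ completions. A full matrix is an \emph{atom} if $\coker A=F/AE$ is a simple module. A \emph{solution} of $A$ is a vector $\psi=e\psi\in H^{-2}$ with $A\psi=0$.
\end{definition}

By Theorem \ref{proj}, every finitely generated submodule of $\cS^n$ is the image of a bundle under a matrix that is injective on its completion. So if $A$ is full, the finitely generated modules between $AE$ and $F$ are exactly the images of the left factors in factorizations of $A$ into two full matrices.

\begin{proposition}\label{factor}
Let $A\colon E\to F$ be full and not invertible.
\begin{enumerate}
\item $A$ has a nonzero solution. For every nonzero solution $\psi$ there is a cut $f$ such that the element $Af\psi=[A,f]\psi$ of $F$ does not lie in $AE$.
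\item $\coker A$ has finite length, and $A$ is a product of atoms.
\item If $A$ is an atom, then so is $A^*$, and $\operatorname{End}(\coker A)=\C$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) $A$ is not bounded below, so a solution is obtained as in the proof of Theorem \ref{proj}. The Hilbert space $AE\cap\ell^2_\delta$ is the union of the closed convex sets $\{Av\in\ell^2_\delta:v\in E,\ \|v\|_{1/j}\le j\}$. By Baire's theorem, $(A,1-e)$ satisfies \eqref{apriori}. If $Af\psi=Av$ with $v\in E$, then $ef\psi-v$ is a solution in $f\psi+\cS^n$. Now apply Lemma \ref{nocut}.

(2) Let $\delta$ be the rate of $A$ and let $AE\subset\M\subset F$. By Corollary \ref{noeth}, the module $\M_0$ generated by $\M\cap\ell^2_\delta$ is the image of a full matrix $U$ of rate $\delta$. Suppose $\M_0\ne\M$. Adding one generator gives $U=BC$, where the image of $B$ lies in $\M$ and $C$ is full and not invertible. Choose $\psi$ and $f$ for $C$ as in (1). Then $B(Cf\psi)=[U,f]\psi$ lies in $\M\cap\ell^2_\delta$ but not in $\M_0$, a contradiction.

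So all submodules of $\coker A$ are finitely generated, and ascending chains terminate. A strictly descending chain gives factorizations $A=B_jC_j$ for which the images of the $C_j^*$ strictly ascend and contain the image of $A^*$. So descending chains terminate as well. A composition series gives the factorization.

(3) Factorizations of $A$ and of $A^*$ correspond, so $A^*$ is an atom. The division algebra $\operatorname{End}(\coker A)$ acts by bounded operators on the nonzero Hilbert space of adjoints of solutions of $A^*$. A bounded operator has nonempty spectrum, so every endomorphism is a scalar.
\end{proof}

Next we show that linear equations can be solved without loss of rate. This is what allows us to treat several parameters at once. For atoms $D\colon E\to F$ and $D'\colon E'\to F'$, let $\mathfrak B(D,D')$ be the space of all $DU-VD'$ with matrices $U\colon E'\to E$ and $V\colon F'\to F$.

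\begin{proposition}\label{divide}
The following statements hold for all sufficiently small $\delta$.
\begin{enumerate}
\item If $D\colon E\to F$ is full, then $\|v\|_{\A_\delta}\le C\|Dv\|_{\A_\delta}$ for all $v\in E$.
\item For atoms $D,D'$, the space $\mathfrak B(D,D')\cap\A_\delta$ is closed in $\A_\delta$, and each of its elements is obtained from some $U,V\in\A_\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) It suffices to treat an atom. Since $\coker D^*$ is simple, Proposition \ref{factor} gives
$$1_E=D^*c_0+(D^*f\psi)c$$
with matrices $c_0,c$, a cut $f$ and a solution $\psi$ of $D^*$. Put $u=Dv$. Then $u^*\psi=0$, so $v^*=u^*c_0+([u^*,f]\psi)c$. Now use \eqref{c1} in $\A_\delta$.

(2) In the same way write $1_{F'}=D'c_0+(D'f\psi)c$ with $D'\psi=0$. If $X=DU-VD'$, then $X\psi=DU\psi$. It follows that $V=DW+V_1$, where
$$W=Uc_0+e([U,f]\psi)c,\qquad V_1=-Xc_0+\big([D,f]U\psi-[X,f]\psi\big)c .$$
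So $X=DU_1-V_1D'$ with $U_1=U-WD'$. By \eqref{c1} and (1),
$$\|U_1\|_{\A_\delta}+\|V_1\|_{\A_\delta}\le C\big(\|X\|_{\A_\delta}+\|U\|_{H^2}\big).$$
This proves the second assertion. For $U,V\in\A_\delta$ it also bounds the distance from $(U,V)$ to the kernel of $(U,V)\mapsto X$. Since $\A_\delta\subset H^2$ is compact, this map has closed range.
\end{proof}

Finally, fix finitely many atoms $D_\alpha\colon E_\alpha\to F_\alpha$ with non-isomorphic cokernels, and a small $\delta$. For a finite-dimensional graded Hilbert space $K=\bigoplus K_\alpha$ put
$$E_K=\bigoplus E_\alpha\otimes K_\alpha,\qquad F_K=\bigoplus F_\alpha\otimes K_\alpha,\qquad D=\bigoplus D_\alpha\otimes1 .$$
Let $\mathfrak N_{\alpha\beta}$ be the orthogonal complement of $\mathfrak B(D_\alpha,D_\beta)\cap\A_\delta$ in $\Hom(E_\beta,F_\alpha)\cap\A_\delta$. We call $X\colon E_K\to F_K$ \emph{reduced} if it lies in $\bigoplus\mathfrak N_{\alpha\beta}\otimes\Hom(K_\beta,K_\alpha)$. The \emph{coefficients} of $X$ are the maps $K_\beta\to K_\alpha$ obtained by evaluating an entry of the first tensor factor at a point of $\Gamma$. We call $X$ \emph{nilpotent} if its coefficients generate a nilpotent algebra.

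\begin{lemma}\label{sub}
Let $X$ be reduced and nilpotent. Then $A=D+X$ is full. Every module between $AE_K$ and $F_K$ has the form $AE_K+F_{K'}$, where $K'\subset K$ is graded and invariant under the coefficients of $X$.
\end{lemma}

\begin{proof}
Let $K^j$ be the common kernel of all products of $j$ coefficients, with $K^0=0$. The matrix $A$ is triangular for this filtration, and its diagonal is $D$. So $A$ is full, and the composition factors of $\coker A$ are among the $\coker D_\alpha$.

A nonzero submodule of $\coker A$ therefore contains the image of a nonzero map from some $\coker D_\alpha$. Lift this map to $W\colon F_\alpha\to F_{K^j}$ with $j$ minimal. Then $WD_\alpha=AU$, and $U$ takes values in $E_{K^j}$ by triangularity. By Proposition \ref{factor}(3), we can change the lift so that
$$W=1\otimes v+W',\qquad U=1\otimes v+U',$$
where $W'$ and $U'$ take values at level $j-1$. By minimality, $v\in K_\alpha^j\setminus K^{j-1}$. Then
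$$X(1\otimes v)=W'D_\alpha-DU'-XU' .$$
Suppose $j\ge2$, and work modulo $K^{j-2}$. The last term vanishes. The left side has components in the spaces $\mathfrak N$, and the right side has components in the spaces $\mathfrak B$. So both sides vanish, and $v\in K^{j-1}$, a contradiction.

Thus $j=1$. The submodule contains the image of $F_\alpha\otimes v$, and $v$ is killed by all coefficients. Pass to $K/\C v$ and use induction.
\end{proof}

\section{The solution of Problems 1 and 2}

We use one more known fact: the traces of all projections in the algebras $M_n(\cS)$ have a common denominator \cite{BMM}. It also follows from the Baum--Connes isomorphism \cite{MY}, which makes $K_0(C_r^*\Gamma)$ finitely generated and the trace rational on it \cite{Lu}.

To cover all ways of approaching the boundary, we fix an ultrafilter $\U$ on $\Omega$, whose points we now call $t$. All limits are taken along $\U$, and all statements about functions of $t$ are meant to hold on some member of $\U$. In particular, a function is \emph{definable along} $\U$ if it agrees with a definable function on a member of $\U$.

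A matrix-valued function is \emph{tame} if it has the form $\mathbf A(y(t))$. Here $y$ is definable along $\U$ with a limit $y_*\in\C^N$, and $\mathbf A$ is holomorphic near $y_*$ with values in the matrices of some fixed rate. Sums and products of tame functions are tame. So is the inverse of a tame function with invertible limit.

\begin{lemma}\label{finite}
Let $\mathbf X$ be holomorphic near $y_*$ with values in matrices over $\A_\delta$. There are finitely many $g_\nu\in\Gamma$ and holomorphic germs $a_\nu$ with values in the scalar algebra $\A_\delta$ such that
$$\mathbf X(y)=\sum_\nu a_\nu(y)Y_\nu(y),\qquad Y_\nu(y)=\mathbf X(y)(g_\nu).$$
\end{lemma}

\begin{proof}
The functions $y\mapsto\mathbf X(y)(g)$, $g\in\Gamma$, generate a coherent sheaf, and finitely many of them generate it on a small polydisc $\Delta$. By Cartan's Theorem B they define a surjection of $\mathcal O(\Delta)^m$ onto the Fr\'echet space $\mathcal F$ of its sections. These spaces are nuclear, so the map remains surjective after taking the completed tensor product with $\A_\delta$. The function $\mathbf X$ is the limit of its truncations, so it lies in $\mathcal F\hat\otimes\A_\delta$.
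\end{proof}

\begin{theorem}\label{along}
Let $A$ be a tame square matrix such that $A(t)$ is invertible. Then $\tau(A^{-1}B)$ is definable along $\U$ for every tame $B$.
\end{theorem}

We may replace $A$ by a tame invertible $A'$ whenever $A^{-1}=c\,UA'^{-1}V$ with tame $U,V$ and a definable scalar $c$. The first three steps below use this freedom to reach a normal form in which Lemma \ref{sub} applies. The fourth shows that any remaining blow-up is triangular and can be scaled away. The fifth applies Theorem \ref{kur}.

\begin{proof}
\textbf{Step 1: Removing the kernel.} Suppose that the limit $A_*$ has kernel projection $p\ne0$, and put $e=1-p$. By Theorem \ref{proj}, $A_*$ is a full matrix between two bundles. By Proposition \ref{divide}(1), the map $U\mapsto A_*U$ from $eM_n(\A_\delta)p$ to $M_n(\A_\delta)p$ has a bounded left inverse $J$ for small $\delta$.

The map $U\mapsto J(AU)$ tends to the identity. So the equation $J(A(p+U))=0$ has a tame solution $U=eUp$. The matrix $X=A(p+U)$ is nonzero, since $A$ is invertible. In the notation of Lemma \ref{finite} put $c=\sum_\nu|Y_\nu|$. Then $X/c$ is tame and has a limit $X_*\ne0$ with $JX_*=0$. By Proposition \ref{divide}(1), $X_*\notin A_*M_n(\cS)$.

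Replace $A$ by
$$A\big(e+c^{-1}(p+U)\big)=Ae+X/c .$$
The image of the new limit is $A_*\cS^n+X_*\cS^n$, which is strictly larger than $A_*\cS^n$. This can be repeated only finitely often. Indeed, the traces of the range projections have a common denominator, so these projections eventually stabilize. After that, Proposition \ref{factor}(2) bounds the chain. So we may assume that $A_*$ is full. If it is invertible, $A^{-1}$ is tame and we are done.

\textbf{Step 2: Linearization.} Otherwise write $A_*=C_1\cdots C_l$ with atoms $C_i\colon E_i\to E_{i-1}$, where $E_0=E_l=\cS^n$. Put $w=|y-y_*|^{1/l}$. Then $w\ne0$ and $A=A_*+w^lX$ with $X$ tame. Define
$$\hat A(v_1,\dots,v_l)=\big(C_1v_1+wXv_l,\ C_2v_2-wv_1,\ \dots,\ C_lv_l-wv_{l-1}\big).$$
Eliminating $v_1,\dots,v_{l-1}$ shows that $\hat A$ is invertible and that $A^{-1}=w^{1-l}[\hat A^{-1}]_{l,1}$. The matrix $\hat A$ is tame, with limit $C_1\oplus\dots\oplus C_l$.

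\textbf{Step 3: Normal form.} By Schanuel's lemma, atoms with isomorphic cokernels differ by isomorphisms of bundles once identity blocks are added. So we can make the limit equal to $D\oplus1$, with $D$ as in Lemma \ref{sub}. Block elimination splits off a summand with invertible limit, which we discard. We are left with a tame $A\colon E_K\to F_K$ with limit $D$. The source and target of $\hat A$ were isomorphic, so $E_K\oplus Z$ and $F_K\oplus Z$ are free of the same rank for some bundle $Z$.

Consider the map $(U,V,X)\mapsto(1+V)(D+X)(1+U)$, with $U,V\in\A_\delta$ and $X$ reduced. By Proposition \ref{divide}(2), its differential at $0$ is surjective. It is a map between Hilbert spaces, so it has a holomorphic local section. We may therefore assume that $A=D+X$, where $X$ is tame and reduced and tends to $0$.

\textbf{Step 4: Rescaling.} The group $G=\prod_\alpha GL(K_\alpha)$ acts by conjugation. It fixes $D$ and preserves reducedness. For each $t$, consider the $\gamma\in G$ with $\|\gamma X\gamma^{-1}\|_{\A_\delta}\le1$. Among them choose $\gamma(t)$ for which $1+\|\gamma A^{-1}\gamma^{-1}\|_{H^{-2}}$ is at most twice its infimum. Put
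$$R=\gamma A^{-1}\gamma^{-1},\qquad\Lambda=\|R\|_{H^{-2}} .$$
We claim that $\Lambda$ is bounded.

Write $X=\sum a_\nu Y_\nu$ as in Lemma \ref{finite}. The matrices $\gamma Y_\nu\gamma^{-1}$ are values of $\gamma X\gamma^{-1}$, so they are bounded. Hence $\gamma X\gamma^{-1}$ converges in $\A_\delta$ to a reduced $X'$. Traces of products of coefficients are invariant under conjugation and tend to $0$. So $X'$ is nilpotent. Put $A'=D+X'$.

Suppose that $\Lambda\to\infty$. Consider all pointwise limits
$$\psi=\lim\Lambda^{-1}Ru,\qquad\psi'=\lim\Lambda^{-1}u'R,$$
where the columns $u(t)$ and the rows $u'(t)$ are bounded in $H^2$. They lie in $H^{-2}$, the convergence holds in every $\ell^2_{-s}$ with $s>0$, and $A'\psi=0=\psi'A'$. Let $e,e'$ be the projections defining $E_K,F_K$. For a cut $f$,
$$R\,[\gamma A\gamma^{-1},f]\,R=efR-Rfe' .$$
The right side has norm $O(\Lambda)$ from $H^2$ to $H^{-2}$. Dividing by $\Lambda^2$ and using \eqref{c1}, we get
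\begin{equation}\label{wronsk}
\psi'*(A'f\psi)=0 .
\end{equation}

By Lemma \ref{sub}, the submodule of $F_K$ annihilated by all $\psi'$ equals $A'E_K+F_{K'}$ for an invariant graded $K'$. So every $\psi'$ vanishes on $F_{K'}$. Let $\bar A$ be the full matrix induced by $A'$ on $K/K'$, and let $\bar\psi$ be the image of $\psi$. By \eqref{wronsk}, $\bar Af\bar\psi\in\bar AE_{K/K'}$ for all cuts $f$. Proposition \ref{factor}(1) gives $\bar\psi=0$. Since $u$ and $u'$ were arbitrary, the orthogonal projection $\Pi$ onto $K'$ satisfies
$$\|R-\Pi R(1-\Pi)\|_{H^{-2}}=o(\Lambda).$$

Choose a homogeneous orthonormal basis of $K$ that begins with a basis of $K'$ and in which $X'$ is strictly upper triangular. Then $\Pi R(1-\Pi)$ is strictly upper triangular too. Conjugation by $\gamma_0=\operatorname{diag}(4,4^2,\dots)$ multiplies the norm of such a matrix by at most $\frac14$. So $\gamma_0\gamma$ is admissible, and it replaces $\Lambda$ by at most $(\frac14+o(1))\Lambda$. This contradicts the choice of $\gamma$ and proves the claim.

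\textbf{Step 5: The finite system.} Regard the $Y_\nu$ as independent variables, and consider the holomorphic family
$$(y,Y)\mapsto\Big(D+e'\sum_\nu a_\nu(y)Y_\nu\,e\Big)\oplus1_Z .$$
Fixed isomorphisms turn it into a family of square matrices. The points $(y(t),\gamma Y(y(t))\gamma^{-1})$ converge. At these points the inverses are bounded in $H^{-2}$ by Step 4, so they converge in $\ell^2_{-s}$. Let $\X$ be given by Theorem \ref{kur}, applied with a rate smaller than that of $B$. Let $\rho(\xi)\colon F_K\to E_K$ be the corresponding block of $r(\xi)$.

We do not know that $\gamma(t)$ is definable, so we quantify over it. Let $\mathcal G_t$ be the set of $(\gamma,\xi)\in G\times\X$ such that $\xi$ lies over $(y(t),\gamma Y(y(t))\gamma^{-1})$. On $\mathcal G_t$ define
$$\zeta_t(\gamma,\xi)=\tau\big(\gamma^{-1}\rho(\xi)\gamma B(t)\big).$$
Both objects are definable, jointly with $t$. By Theorem \ref{kur}, $\mathcal G_t$ has a point near which $\zeta_t$ is constant with value $\tau(A(t)^{-1}B(t))$.

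The values that $\zeta_t$ takes at points of local constancy form a countable definable set. This set is therefore finite, of size bounded independently of $t$. Ordering it lexicographically gives finitely many definable functions of $t$. One of them agrees with $\tau(A^{-1}B)$ on a member of $\U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Phi(t)=\tau(t^{-1}B)$ for $t\in\Omega$. For a Euclidean norm on $\V$, the function $t/|t|$ is tame along every ultrafilter. By Theorem \ref{along}, every ultrafilter contains a set on which $\Phi$ agrees with a definable function. Hence finitely many such sets cover $\Omega$. So there are definable functions $\varphi_1,\dots,\varphi_m$ on $\V$ with $\Phi(t)\in\{\varphi_1(t),\dots,\varphi_m(t)\}$ for all $t\in\Omega$.

Let $\Omega'\subset\Omega$ be definable. Divide it into connected cells on which the $\varphi_i$ are continuous and any two are either identical or nowhere equal. Since $\Phi$ is continuous, it equals a single $\varphi_i$ on each cell. Thus $\Phi$ is definable on every definable subset of $\Omega$.

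Apply this to the span of $1$ and $\V^*\V$. It shows that $\tau((z-A^*A)^{-1}B')$ is definable in $(A,z)\in\V\times(\C\setminus[0,\infty))$ for each $B'$. By Stieltjes inversion, $A$ is invertible if and only if $|\Im\tau((z-A^*A)^{-1})|/\Im z$ is bounded for $z$ near $0$ in the upper half-plane. This is a definable condition. So $\Omega$ itself is definable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conseq}]
(1) The Cauchy transform $G_A(z)=\frac1n\tau((z-A)^{-1})$ is definable in $(A,z)$. So $-\frac1\pi\lim_{\eta\downarrow0}\Im G_A(x+i\eta)$ exists in $[0,\infty]$ and is definable in $(A,x)$. It is the density of the absolutely continuous part, and the singular part is carried by the set where it is infinite. That set is null and definable, hence finite. Analytic cell decomposition gives $N$. Definable functions of one variable have convergent Puiseux expansions, and only finitely many leading exponents occur in a definable family \cite{DM}.

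(2) The spectrum is definable by Theorem \ref{main}. So is the continuous function $z\mapsto\min\operatorname{sp}|z-A|^2$, and the \L ojasiewicz inequality gives the resolvent bound.

The subharmonic functions $u_\eta(z)=\frac1{2n}\tau\log(|z-A|^2+\eta^2)$ decrease to the potential $u$ of the Brown measure. So $\partial u_\eta\to\partial u$ in $L^1_{\rm loc}$. The function
$$\partial u_\eta(z)=\tfrac1{2n}\tau\big((|z-A|^2+\eta^2)^{-1}(z-A)^*\big)$$
is definable in $(z,\eta)$. Hence $\partial u$ agrees almost everywhere with a definable function $g$, and the Brown measure is $\frac2\pi\bar\partial g$.

The function $g$ is real analytic off finitely many points and analytic arcs. After removing finitely many more points, we apply Puiseux's theorem with parameters \cite{Pa}. In analytic coordinates in which an arc is $\{y=0\}$, it gives on each side a convergent expansion $g=\sum_{j\ge j_0}c_j(x)|y|^{j/q}$ with analytic $c_j$. A negative leading exponent would make $\bar\partial g$ non-integrable. So $g$ has analytic boundary values, and their difference gives an analytic density on the arc.

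(3) The function $F(A,\eta)=\eta^2\tau((|A|^2+\eta^2)^{-1})$ is definable and decreases to $\dim\ker A$ as $\eta\downarrow0$. This dimension is upper semicontinuous and takes discrete values, so the injective $A$ form an open set. On a closed ball in this set, $\sup_AF(A,\eta)\to0$ by Dini's theorem. Being definable, the supremum is $O(\eta^a)$ for some $a>0$. Also, $F$ is Lipschitz in $A$ with constant $C/\eta$. The formula
$$\tau(\log|A|)=\tfrac12\tau\log(|A|^2+1)-\int_0^1F(A,\eta)\frac{d\eta}\eta$$
now gives finiteness and H\"older continuity.

At a non-injective $A$ the determinant is zero and upper semicontinuous, hence continuous. Finally, if $A'\to A$, the potentials of the Brown measures converge pointwise. They are subharmonic and locally uniformly bounded above, so they converge in $L^1_{\rm loc}$.
\end{proof}

\section{Examples}

\begin{example}[Hyperbolic lattices]
Let $\V$ consist of all $n\times n$ matrices supported in a fixed finite subset of $\Gamma$. The theorems describe all periodic operators of that range at once, with arbitrary complex weights. This includes non-reversible random walks and non-Hermitian hopping on regular hyperbolic tessellations. No splitting of the group is used, so hyperbolic groups with property (T) are covered. By Theorem \ref{conseq}(2), the resolvent of a quasinilpotent matrix over $\C\Gamma$ has a pole at $0$, so every such matrix is nilpotent.
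\end{example}

\begin{example}[Interacting random matrices and $q$-Gaussians]
Let $\Gamma$ be free on $a_1,b_1,\dots,a_d,b_d$. The elements $a_j+a_j^{-1}+b_j+b_j^{-1}$ are free, with density $2\sqrt{12-x^2}/(\pi(16-x^2))$. The increasing map from this law to the semicircle law is analytic near the support, since both densities have square root edges. By functional calculus, $\cS$ contains a standard semicircular family $s_1,\dots,s_d$.

Consider $d$ random matrices with potential $\frac12\sum X_j^2+tW(X_1,\dots,X_d)$, where $W$ is a selfadjoint polynomial and $t$ is small and real. Impose a norm cutoff if the potential is not confining. Guionnet and Shlyakhtenko \cite{GS} show that the limiting free Gibbs law is the joint distribution of $d$ power series $\sum_wc_w\,w(s_1,\dots,s_d)$ with $\sum_w|c_w|4^{|w|}<\infty$. They show the same for $d$ $q$-Gaussian variables when $|q|<q_0(d)$.

For small $\delta$, each $s_j$ has norm less than $4$ on $\ell^2_\delta$. So these series lie in $\cS$. Theorems \ref{main} and \ref{conseq} therefore hold for the space of all matrix polynomials of given size and degree in these variables.
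\end{example}

\begin{example}[Commuting variables]
A selfadjoint matrix over $\C[\Gamma\times\Z^d]$ is a direct integral, over a torus, of matrices in one space $\V$. The positions of their atoms are finitely many definable functions on the torus. Off a null set, each function is analytic on finitely many open cells. On each cell it is constant or sends Lebesgue measure to an absolutely continuous measure. So the distribution has finitely many atoms and no singular continuous part.
\end{example}

\begin{example}[The role of the hypotheses]
Theorem \ref{main} fails for $\Z^2$, where the density of the simple random walk has a logarithmic singularity. Over the lamplighter group there are singular continuous distributions \cite{GrS}. Exponential decay cannot be replaced by rapid decay, even for $\Gamma=\Z$, because a smooth function on the circle can be constant on infinitely many arcs with distinct values.
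\end{example}

\end{document}
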